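\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\G}{\mathbb G}
\newcommand{\D}{\mathcal D}
\begin{document}

\centerline{\bf Picard type theorems for mappings with bounded}
\centerline{\bf $(p,q)$-distortion on arbitrary Carnot groups}
\vskip 0.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{ABSTRACT.}

{\small Ukhlov and Vodopyanov proved that an open and discrete mapping of a Carnot group with bounded $(p,q)$-distortion, $\nu-1<q\le p\le\nu$, omits at most a set of capacity zero. We prove that the omitted set is finite, bound its cardinality by a power of the distortion, and obtain a defect relation and a big Picard theorem. We also show that openness and discreteness follow from the analytic hypotheses. In particular, the theorems of Reshetnyak and Rickman hold on every Carnot group.}
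\vskip 0.5cm

\centerline{\bf Introduction}

Let $\Omega$ be a domain in a Carnot group $\G$ of homogeneous dimension $\nu$, and let $1\le q\le p<\infty$. This paper concerns the values taken by Sobolev mappings $f:\Omega\to\G$ for which the function
$$
K_p(x,f)=\inf\{k\ge0: |D_Hf(x)|\le kJ(x,f)^{1/p}\}
$$
belongs to $L_\kappa(\Omega)$, where $1/\kappa=1/q-1/p$.

For $\G=\mathbb R^n$ and $p=q=n$ these are the quasiregular mappings. Yu.~G.~Reshetnyak [16] proved that they are open and discrete unless constant; see [15,\,24] for unbounded distortion. S.~Rickman [17,\,18] proved that a nonconstant entire quasiregular mapping omits only finitely many values and satisfies a defect relation. For a later proof and a recent extension of his Picard theorem see [4,\,11].

The two-index scale on Carnot groups was studied by A.~Ukhlov and S.~K.~Vodopyanov [22], and a weighted version is treated in [3]. The Liouville type theorem [22, Theorem~A] says that, for $\nu-1<q\le p\le\nu$, the set omitted by an open and discrete entire mapping of this class has zero capacity in $W^1_s(\G)$, $s=p/(p-\nu+1)$. For $p<\nu$ this means that the mapping is onto. For $p=\nu$ it leaves room for an uncountable omitted set.

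Our purpose is to replace this set by a finite one and to remove the topological assumptions, with no restriction on the group.

We write $f\in\D_{p,q}(\Omega)$ if $f:\Omega\to\G$ is continuous and nonconstant, and

1) $f\in W^1_{1,\loc}(\Omega)$, and $f$ maps null sets to null sets (Luzin condition $\mathcal N$);

2) $J(x,f)\ge0$ a.~e.\ and $J(\cdot,f)\in L_{1,\loc}(\Omega)$;

3) $K_{p,q}(f)=\|K_p(\cdot,f)\mid L_\kappa(\Omega)\|<\infty$.

The mappings with bounded $(p,q)$-distortion of [22] are the open and discrete members of this class. The class $\D_{\nu,\nu}$ consists of all nonconstant $f\in W^1_{\nu,\loc}$ with $|D_Hf|^\nu\le KJ(x,f)$ for some $K$, because such mappings have a continuous representative satisfying condition $\mathcal N$ [12]. For $f\in\D_{\nu,\nu}$ let $K_O$ and $K_I$ be the least constants such that
$$
|D_Hf|^\nu\le K_OJ(x,f),\qquad J(x,f)\,|(D_Hf)^{-1}|^\nu\le K_I
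$$
a.~e.\ on the set where $J(x,f)>0$. We put
$$
\Lambda=(K_OK_I)^{\frac{\nu-1}{\nu}}.
$$
By (2) below, $1\le\Lambda\le K_O^{\nu-1}$. Let $N(y,f,E)=\sharp(f^{-1}(y)\cap E)$, let $i(x,f)$ be the local index, and set
$$
n(t,a)=\sum_{x\in f^{-1}(a)\cap B(0,t)}i(x,f),\qquad
A(t)=\frac1{|B(0,1)|}\int\limits_{B(0,1)}N(y,f,B(0,t))\,dy .
$$

Our main result is the following Picard type theorem.

{\bf Theorem~A.} Let $\G$ be any Carnot group and $f\in\D_{p,q}(\G)$, $\nu-1<q\le p\le\nu$.

$1)$ If $q<\nu$, then $p<\nu$ and $f(\G)=\G$.

$2)$ If $p=q=\nu$, then $\G\setminus f(\G)$ contains at most $C\Lambda$ points, where $C$ depends only on $\G$. Moreover, there is a set $E\subset[1,\infty)$ with $\int_E dt/t<\infty$ such that
$$
\limsup_{t\to\infty,\ t\notin E}\ \sum_{j=1}^l\Bigl(1-\frac{n(t,a_j)}{A(t)}\Bigr)_+\le C\Lambda
$$
for all distinct points $a_1,\dots,a_l\in\G$.

At an isolated singularity, finitely many omitted values can replace the omitted set of positive capacity required in [22, Theorem~B].

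{\bf Theorem~B.} Let $f\in\D_{\nu,\nu}(B(b,R_0)\setminus\{b\})$ omit more than $C\Lambda$ points of $\G$, where $C$ depends only on $\G$. Then $f$ has a limit at $b$ in the one-point compactification $\G\cup\{\infty\}$.

The next theorem shows that in this range of exponents $\D_{p,q}$ coincides with the class of [22]. In particular, the index $i(x,f)$ used above is defined and positive.

{\bf Theorem~C.} Every $f\in\D_{p,q}(\Omega)$, $\nu-1<q\le p\le\nu$, is open, discrete and sense-preserving.

All three theorems rest on a form of the push-forward estimate [22, Theorem~C] which contains no multiplicity factor and needs no topological assumption.

{\bf Theorem~D.} Let $f\in\D_{p,q}(\Omega)$, $\nu-1<q\le p<\infty$, and put $s=p/(p-\nu+1)$, $r=q/(q-\nu+1)$. If $\varphi\ge0$ is a Lipschitz function with compact support in $\Omega$, then
$$
v_\varphi(y)=\Bigl(\sum_{x\in f^{-1}(y)}\varphi(x)^s\Bigr)^{1/s}
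$$
belongs to $W^1_s(\G)$, and for every Borel set $E\subset\G$
$$
\|\nabla_Hv_\varphi\mid L_s(E)\|\le K_{p,q}(f)^{\nu-1}\,\|\nabla_H\varphi\mid L_r(f^{-1}(E))\|.
$$

We now fix the notation. The Lie algebra of $\G$ is $V_1\oplus\dots\oplus V_m$, where $[V_1,V_k]=V_{k+1}$, $V_{m+1}=0$ and $n_1=\dim V_1\ge2$. Thus $\nu=\sum k\dim V_k\ge m+1$. Exponential coordinates identify $\G$ with $\mathbb R^N$, and Lebesgue measure is bi-invariant. The dilations are denoted by $\delta_t$. We fix an orthonormal basis $X_1,\dots,X_{n_1}$ of $V_1$ and write $\nabla_Hu=(X_1u,\dots,X_{n_1}u)$. The Carnot--Carath\'eodory metric $d$ is geodesic. Balls and Lipschitz functions refer to this metric, and $\lambda B$ is the ball concentric with $B$ and $\lambda$ times as large. For $B=B(z,\rho)$ we set
$$
u_B=\frac1{|B|}\int\limits_Bu,\qquad
\langle u\rangle_B=\Bigl(\frac1{|B|}\int\limits_B|u|^\nu\Bigr)^{1/\nu},\qquad
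\varphi_B=\min\bigl\{1,(2-d(z,\cdot)/\rho)_+\bigr\}.
$$
The $L_\tau$-norm over the whole domain of a function is abbreviated to $\|\cdot\|_\tau$. Positive constants $C,c$ depend only on $\G$ and the exponents.

We use the Poincar\'e inequality on balls and the Sobolev and Morrey inequalities on $\G$; see [7]. By mollification, the Sobolev inequality $\|u\|_{\nu/(\nu-1)}\le C\|\nabla_Hu\|_1$ extends to compactly supported integrable functions whose derivatives $X_iu$ are finite measures.

Sobolev mappings are understood as in [22,\,25]: the functions $d(z,f(\cdot))$, $z\in\G$, belong to $W^1_{q,\loc}$, and their horizontal gradients have a common majorant in $L_{q,\loc}$. The horizontal differential $D_Hf(x):V_1\to V_1$, with operator norm $|D_Hf(x)|$, extends a.~e.\ to a graded homomorphism $Df(x)$. We write $J=J(x,f)=\det Df(x)$ and
$$
f_*u(y)=\sum_{x\in f^{-1}(y)}u(x).
$$

On Carnot groups, Reshetnyak's theorem was proved for groups of $H$-type, and for two-step groups that carry a locally Lipschitz singular $\nu$-harmonic function, in works of J.~Heinonen and I.~Holopainen, N.~S.~Dairbekov, and Vodopyanov [5,\,8,\,26]. B.~Kleiner, S.~M\"uller and X.~Xie [12] extended the pullback of locally Lipschitz $\nu$-harmonic functions to all groups. For integrable distortion, openness and discreteness were obtained on $H$-type groups by S.~G.~Basalaev and Vodopyanov [2], and for quasilight mappings of general groups by D.~V.~Isangulova [10]. The Picard theorem and the defect relation were proved on $H$-type groups by I.~Markina and Vodopyanov [13], who use horizontal polar coordinates and do not specify the dependence on the distortion. They also allow poles, which we do not. To our knowledge, Theorems~A, B and~C were not known on general Carnot groups, even for $p=q=\nu$.

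Our proofs use neither singular solutions nor polar coordinates. Several of their ingredients come from earlier work. Push-forward functions go back to O.~Martio [14], and differentiating them by means of the Piola identity is familiar in elasticity (compare [20]). On a general group this step depends on the approximation theorem of [12]. Lemma~5 plays the role of the logarithmic energy estimates of [15,\,24]. The plan of Sections~3 and~4 is Rickman's [17,\,18]: compare averages of the counting function, use the fact that disjoint tracts are narrow, and count long liftings. The new point is that Theorem~D supplies the estimates for all these steps.

{\bf Proposition~1.} Let $f\in\D_{p,q}(\Omega)$. Then

$1)$ $f\in W^1_{q,\loc}(\Omega)$, and $D_Hf=0$ a.~e.\ on $\{J=0\}$. On almost every integral line of $X_i$ the mapping $f$ is absolutely continuous with speed at most $|D_Hf|$. Hence $|X_i(\psi\circ f)|\le(\Lip\psi)(f)\,|D_Hf|$ for Lipschitz $\psi$, where $\Lip\psi$ is the pointwise Lipschitz constant.

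$2)$ For almost every $x$ the mappings $z\mapsto\delta_{1/\rho}(f(x)^{-1}f(x\delta_\rho z))$ converge to $Df(x)$ in measure on bounded sets as $\rho\to0$.

$3)$ For every measurable $u\ge0$,
\begin{equation}
\int\limits_\Omega uJ\,dx=\int\limits_\G f_*u\,dy. \tag{1}
\end{equation}

$4)$ Where $J>0$,
\begin{equation}
J\le|D_Hf|^\nu,\qquad J\,|(D_Hf)^{-1}|\le|D_Hf|^{\nu-1}. \tag{2}
\end{equation}

$5)$ Let $q\ge\nu-1$, and let $\omega_i=\iota_{X_i}dx$ be the contraction of the volume form with $X_i$. On every open $\Omega'\Subset\Omega$ there are smooth mappings $f_k$ converging uniformly to $f$ such that
$$
\eta\wedge f_k^*\omega_i\to\eta\wedge(Df(x))^*\omega_i\quad\text{in }L_1(\Omega')
$$
for all $i$ and all left-invariant $1$-forms $\eta$.

{\sc Proof.} H\"older's inequality gives $|D_Hf|\le K_pJ^{1/p}\in L_{q,\loc}$. With this, assertions 1--3 are standard [25,\,27]; condition $\mathcal N$ is used in (1). The space $V_k$ is a quotient of $V_1^{\otimes k}$, and in the quotient norm $Df|_{V_k}$ has norm at most $|D_Hf|^k$. Estimating the determinant on each layer gives (2).

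Assertion~5 is a case of [12, Theorem~1.3]. Its hypotheses hold because $\omega_i$ is left-invariant of weight $1-\nu$, the form $\eta$ has weight at most $-1$, and $q\ge\nu-1\ge m$. The value $f_k(x)$ is the centre of mass of a probability measure carried by the image of a small ball about $x$. The centre of mass is a polynomial in the moments [12, Theorem~1.1], so the convergence is uniform for continuous $f$. \hfill$\square$

The next statement is purely topological; see [18, Sections I.4 and II.3] and [14]. It will be used only after Theorem~C has been proved.

{\bf Proposition~2.} Let $f:\Omega\to\G$ be continuous, open, discrete and sense-preserving.

$1)$ Every $x$ has arbitrarily small connected neighborhoods $U\Subset\Omega$ such that $f(\partial U)=\partial f(U)$ and $\sum_{z\in f^{-1}(y)\cap U}i(z,f)=i(x,f)$ for $y\in f(U)$. For $u\in C_0(\Omega)$ the function $\sum_{x\in f^{-1}(y)}i(x,f)u(x)$ is continuous in $y$.

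$2)$ Let $\gamma:[0,t_1)\to\G$ be a curve, $t_1\le\infty$, and let $F\subset f^{-1}(\gamma(0))$ be finite. There is a system of maximal liftings of $\gamma$, of which $i(x,f)$ start at each $x\in F$, such that at any time a point $z$ is occupied by at most $i(z,f)$ of them.

$3)$ A maximal lifting that stays in a compact subset of $\Omega$ is defined on all of $[0,t_1)$. If also $\gamma(t)\to a$ as $t\to t_1$, it converges to a point $x\in f^{-1}(a)$. At most $i(x,f)$ members of a system converge to the same $x$.

We need two consequences of the Poincar\'e inequality. The first is a form of a known estimate [9, Theorem~5.9].

{\bf Lemma~1.} Let $\nu-1<q\le\nu$, let $B$ be a ball of radius $\rho$, and let $u\in W^1_q(2B)$ be continuous. If $F\subset\overline B$ is a continuum with $\diam F\ge\rho/2$, then
$$
\min_F|u-u_{2B}|^q\le C\rho^{q-\nu}\int\limits_{2B}|\nabla_Hu|^q\,dx.
$$

{\sc Proof.} We may take $\rho=1$. Put $h=\min_F|u-u_{2B}|$. For $x\in F$ we have $|u_{B(x,1)}-u_{2B}|\le C\|\nabla_Hu\mid L_q(2B)\|$. If the right side is at least $h/2$, we are done. Otherwise telescoping gives
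$$
\frac h2\le|u(x)-u_{B(x,1)}|\le C\sum_{k\ge0}2^{-k(1-\frac{\nu-1}q)}\Bigl(2^k\int\limits_{B(x,2^{-k})}|\nabla_Hu|^q\Bigr)^{1/q}.
$$
So every $x\in F$ has a radius $\rho_x\le1$ with $\int_{B(x,\rho_x)}|\nabla_Hu|^q\ge ch^q\rho_x$. Choose disjoint balls of this kind whose fivefold enlargements cover $F$. Since $F$ is connected, their radii add up to at least $\diam F/10$. Summation proves the lemma. \hfill$\square$

{\bf Lemma~2.} Let $v\in W^1_\nu(\G)$. For a ball $B$ and integers $T\ge1$, $0\le k\le T$,
\begin{equation}
|\langle v\rangle_{2^{-k}B}-\langle v\rangle_B|^\nu\le CT^{\nu-1}\int\limits_B|\nabla_Hv|^\nu\,dy. \tag{3}
\end{equation}
For any two balls, $|\langle v\rangle_{B'}-\langle v\rangle_{B''}|\le C(B',B'')\|\nabla_Hv\|_\nu$.

{\sc Proof.} On every ball $B'$, the numbers $\langle v\rangle_{B'}$ and $|v_{B'}|$ differ by at most $C\|\nabla_Hv\mid L_\nu(B')\|$. Let $B$ have radius one, and put $w=\sum_{i=0}^{T-1}2^{i(\nu-1)}\chi_{2^{-i}B}$. Telescoping gives $|v_{2^{-k}B}-v_B|\le C\int_Bw|\nabla_Hv|$. Since $\int w^{\nu/(\nu-1)}\le CT$, H\"older's inequality yields (3). For the last assertion, apply the Poincar\'e inequality in a ball containing $B'\cup B''$. \hfill$\square$

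\bigskip
\centerline{\bf 1.~Push-forward functions}

In this section $f\in\D_{p,q}(\Omega)$ and $\nu-1<q\le p<\infty$.

{\bf Lemma~3.} Almost every $y\in\G$ has the following property: if $U\Subset\Omega$ is open and $y\notin f(\partial U)$, then $\deg(f,U,y)=N(y,f,U)$.

{\sc Proof.} Call $x$ good if $J(x,f)>0$, assertion~2 of Proposition~1 holds at $x$, and $x$ is an $L_q$-Lebesgue point of $|D_Hf|$. By (1), for almost every $y$ the set $f^{-1}(y)$ is locally finite and consists of good points. By additivity of the degree, it suffices to find arbitrarily small neighborhoods of a good point $x$ on which $f$ has degree one at $f(x)$.

Let $P=Df(x)$ and $f^\rho(z)=\delta_{1/\rho}(f(x)^{-1}f(x\delta_\rho z))$. Put
$$
u_\rho(z)=d(f^\rho(z),Pz),\qquad 2\varepsilon=\min_{d(0,z)\ge1}d(0,Pz)>0.
$$
On $B(0,4)$ we have $u_\rho\to0$ in measure and $|X_iu_\rho|\le|D_Hf^\rho|+|D_Hf(x)|$, where the right side converges in $L_q$. Hence $\min\{(u_\rho-\varepsilon)_+,\varepsilon\}\to0$ in $W^1_q(B(0,4))$. By Lemma~1, for small $\rho$ no component of the compact set
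$$
W=\{z:1\le d(0,z)\le2,\ u_\rho(z)\ge2\varepsilon\}
$$
meets both boundary spheres. Therefore $W$ is a disjoint union of compact sets $W_1$ and $W_2$, where $W_1$ misses the outer sphere and $W_2$ misses the inner one.

Take an open set $U$ with $\overline{B(0,1)}\cup W_1\subset U\Subset B(0,2)\setminus W_2$. On $\partial U$ we have $u_\rho(z)<2\varepsilon\le d(0,Pz)$. So the homotopy $Pz\cdot\delta_t((Pz)^{-1}f^\rho(z))$, $0\le t\le1$, omits $0$ on $\partial U$. Thus $\deg(f^\rho,U,0)=\deg(P,U,0)=1$. Since translations and dilations preserve orientation, $x\delta_\rho U$ is the required neighborhood. \hfill$\square$

For a Lipschitz function $\varphi$ with compact support in $\Omega$, put $\xi_\varphi=((D_Hf)^{-1})^{T}\nabla_H\varphi$ where $J>0$, and $\xi_\varphi=0$ elsewhere. By (2),
\begin{equation}
|\xi_\varphi|J\le|D_Hf|^{\nu-1}|\nabla_H\varphi|\in L_1(\Omega). \tag{4}
\end{equation}

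{\bf Lemma~4.} The function $f_*\varphi$ belongs to $W^1_1(\G)$, and $\nabla_H(f_*\varphi)=f_*\xi_\varphi$.

{\sc Proof.} By linearity, mollification, (1) and (4), we may assume that $\varphi\in C_0^\infty(\Omega)$ and $0\le\varphi\le1$. Take the mappings $f_k$ of Proposition~1 near $\supp\varphi$, and define $b_{ik}$ by $d\varphi\wedge f_k^*\omega_i=b_{ik}\,dx$. The form $(Df)^*\omega_i$ equals $J\,\iota_{(D_Hf)^{-1}X_i}dx$ where $J>0$, and it vanishes a.~e.\ where $J=0$. Hence
\begin{equation}
b_{ik}\to J\,(\xi_\varphi)_i\quad\text{in }L_1(\Omega). \tag{5}
\end{equation}

For a regular value $t\in(0,1)$ of $\varphi$ put $w_k(t,y)=\deg(f_k,\{\varphi>t\},y)$. Let $\psi\in C_0^\infty(\G)$. Since $d(\psi\omega_i)=X_i\psi\,dy$, the degree formula for smooth mappings and Stokes' theorem give
\begin{equation}
\int\limits_\G w_k(t,y)X_i\psi(y)\,dy=-\int\limits_{\{\varphi=t\}}\psi(f_k)\frac{b_{ik}}{|\nabla\varphi|}\,d\mathcal H^{N-1}. \tag{6}
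\end{equation}
Here the gradient and the Hausdorff measure are Euclidean. By (6) and the Sobolev inequality,
$$
\|w_k(t,\cdot)\|_{\nu/(\nu-1)}\le Ch_k(t),\qquad
h_k(t)=\sum_i\int\limits_{\{\varphi=t\}}\frac{|b_{ik}|}{|\nabla\varphi|}\,d\mathcal H^{N-1}.
$$
By (5) and the coarea formula, the sequence $h_k$ converges in $L_1(0,1)$. The functions $w_k$ vanish outside a fixed bounded subset of $(0,1)\times\G$. For a set $S$ with sections $S_t$ we have
$$
\iint\limits_S|w_k|\,dy\,dt\le C\int\limits_0^1h_k(t)|S_t|^{1/\nu}\,dt.
$$
It follows that the $w_k$ are equi-integrable.

Condition $\mathcal N$ gives $|f(\{\varphi=t\})|=0$ for regular values $t$. By uniform convergence and Lemma~3, $w_k(t,y)\to N(y,f,\{\varphi>t\})$ almost everywhere, and hence in $L_1$. The integral of this limit in $t$ is $f_*\varphi(y)$. Integrating (6) in $t$ and letting $k\to\infty$, we obtain from (5) and (1)
$$
\int\limits_\G f_*\varphi\,X_i\psi\,dy=-\int\limits_\Omega\psi(f)(\xi_\varphi)_iJ\,dx=-\int\limits_\G\psi\,f_*(\xi_\varphi)_i\,dy .
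$$
This proves the lemma. \hfill$\square$

The following statement contains Theorem~D.

{\bf Theorem~1.} Let $\varphi\ge0$ be Lipschitz with compact support in $\Omega$. Put $v_\varphi=(f_*\varphi^s)^{1/s}$, and let $g_\varphi$ be a Borel representative of $(f_*|\xi_\varphi|^s)^{1/s}$. Then $v_\varphi\in W^1_s(\G)$, $|\nabla_Hv_\varphi|\le g_\varphi$ a.~e., and for every Borel set $E$
\begin{equation}
\|g_\varphi\mid L_s(E)\|\le K_{p,q}(f)^{\nu-1}\|\nabla_H\varphi\mid L_r(f^{-1}(E))\|. \tag{7}
\end{equation}
If $p=q=\nu$, the factor $K_{p,q}(f)^{\nu-1}$ can be replaced by $K_I^{1/\nu}$.

{\sc Proof.} By (1), $\int v_\varphi^s=\int\varphi^sJ<\infty$ and $\int_Eg_\varphi^s=\int_{f^{-1}(E)}|\xi_\varphi|^sJ$. Since $1-1/s=(\nu-1)/p$, inequality (4) gives
$$
|\xi_\varphi|J^{1/s}\le K_p(x,f)^{\nu-1}|\nabla_H\varphi|.
$$
As $1/s=(\nu-1)/\kappa+1/r$, H\"older's inequality proves (7). For $p=q=\nu$ we may use $|\xi_\varphi|^\nu J\le K_I|\nabla_H\varphi|^\nu$ instead.

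Lemma~4 for $\varphi^s$ and H\"older's inequality on the fibre give
$$
|\nabla_H(f_*\varphi^s)|\le s\,f_*(\varphi^{s-1}|\xi_\varphi|)\le s\,(f_*\varphi^s)^{1-1/s}g_\varphi .
$$
Thus $|\nabla_H(f_*\varphi^s+\varepsilon)^{1/s}|\le g_\varphi$ for every $\varepsilon>0$. It remains to let $\varepsilon\to0$. \hfill$\square$

\bigskip
\centerline{\bf 2.~Openness and discreteness}

For a ball $B=B(a,R)$ and an integer $T\ge1$ put
$$
\psi_{B,T}(y)=\min\Bigl\{1,\frac1T\log_2^+\frac R{d(a,y)}\Bigr\}.
$$
This function equals $1$ on $2^{-T}B$ and vanishes outside $B$.

{\bf Lemma~5.} Let $f\in\D_{\nu,q}(\Omega)$, $\nu-1<q\le\nu$, and let $\varphi$ be as in Theorem~1. Then
\begin{equation}
\|\varphi\nabla_H(\psi_{B,T}\circ f)\|_q^\nu\le CK_{\nu,q}(f)^\nu\Bigl(T^{1-\nu}\langle v_\varphi\rangle_B^\nu+\int\limits_Bg_\varphi^\nu\,dy\Bigr). \tag{8}
\end{equation}

{\sc Proof.} Here $s=\nu$. The function $h=\Lip\psi_{B,T}$ is at most $C2^k/(TR)$ on $2^{-k}B\setminus2^{-k-1}B$, $0\le k<T$, and vanishes a.~e.\ outside these rings. By H\"older's inequality and (1), the left side of (8) is at most $CK_{\nu,q}(f)^\nu$ times
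$$
\int\limits_\Omega\varphi^\nu h(f)^\nu J\,dx=\int\limits_\G h^\nu v_\varphi^\nu\,dy\le CT^{-\nu}\sum_{k=0}^{T-1}\langle v_\varphi\rangle_{2^{-k}B}^\nu .
$$
Now apply (3) and Theorem~1 to each term. \hfill$\square$

{\bf Theorem~2} (Theorem~C). Every $f\in\D_{p,q}(\Omega)$, $\nu-1<q\le p\le\nu$, is open, discrete and sense-preserving.

{\sc Proof.} We have $K_\nu(x,f)=K_p(x,f)J^{1/p-1/\nu}$. By H\"older's inequality, $f\in\D_{\nu,q}(\Omega')$ for every domain $\Omega'\Subset\Omega$ on which $f$ is not constant. Such domains exhaust $\Omega$, so we may assume that $p=\nu$.

Fix $a\in\G$ and put $F=f^{-1}(a)$. Let $D$ be a ball with $4D\Subset\Omega$, and use (8) with $\varphi=\varphi_{2D}$ and $B=B(a,1/k)$. The last term of (8) tends to zero as $k\to\infty$, because $g_\varphi\in L_\nu(\G)$. The first term does so too if $T=T_k$ is chosen large enough. We obtain continuous functions $u_k=\psi_{B,T}\circ f$ such that
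$$
0\le u_k\le1,\quad u_k|_F=1,\quad u_k\to\chi_F\ \text{pointwise},\quad\|\nabla_Hu_k\mid L_q(2D)\|\to0 .
$$
By the Poincar\'e inequality, $\chi_F$ is a.~e.\ constant on each such $2D$, and hence on $\Omega$. Since $\Omega\setminus F$ is open and nonempty, $|F|=0$. Consequently $(u_k)_{2D}\to0$.

If $F$ contained a nondegenerate continuum, we could choose $D$ so that $F\cap\overline D$ contains a continuum joining the centre of $D$ to its boundary. This contradicts Lemma~1 for large $k$. Hence $F$ is totally disconnected, that is, $f$ is light.

Let $U\Subset\Omega$ be a domain, let $y\in f(U)\setminus f(\partial U)$, and let $W$ be a ball about $y$ that misses $f(\partial U)$. By Lemma~3 and (1),
$$
|W|\deg(f,U,y)=\int\limits_{U\cap f^{-1}(W)}J\,dx.
$$
If this integral were zero, then $D_Hf$ would vanish a.~e.\ on a nonempty open set and $f$ would not be light. So the degree is positive, and $f$ is sense-preserving. By the Titus--Young theorem [21], a continuous, light and sense-preserving mapping of a domain of $\mathbb R^N$ into $\mathbb R^N$ is open and discrete. \hfill$\square$

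The results of [22] now apply to $f$. We need the following case of [22, Proposition~1], and include its short proof.

{\bf Corollary~1.} If $f\in\D_{\nu,q}(\Omega)$ and $\nu-1<q<\nu$, then $J>0$ a.~e.

{\sc Proof.} Take $U$ as in assertion~1 of Proposition~2, and let $L$ bound the multiplicity of $f$ on $U$. Consider the finite measure
$$
\sigma(E)=\int\limits_{U\cap f^{-1}(E)}K_\nu(x,f)^\kappa\,dx.
$$
It vanishes on null sets, by (1) and because $K_\nu=0$ a.~e.\ on $Z=U\cap\{J=0\}$. If $2B\Subset f(U)$, then $u=(\varphi_B\circ f)|_U$ has compact support in $U$. The Sobolev conjugate of $q$ is $\kappa$, so
$$
|U\cap f^{-1}(B)|\le C\|\nabla_Hu\|_q^\kappa\le CL^{\kappa/\nu}\sigma(2B).
$$
A Whitney covering gives $|U\cap f^{-1}(W)|\le CL^{\kappa/\nu}\sigma(W)$ for every open $W\subset f(U)$. By (1), $|f(Z)|=0$. Taking $W\supset f(Z)$ with $\sigma(W)$ arbitrarily small, we get $|Z|=0$. \hfill$\square$

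{\bf Remark~1.} In $\mathbb R^n$, Theorem~2 fails for $p>n$ and for $q<n-1$. Indeed, consider in the unit ball the following variant of J.~Ball's example [1]:
$$
f(x',x_n)=(|x'|^{\alpha-1}x',\,|x'|^\alpha x_n),\qquad\alpha>0.
$$
It collapses a segment, and $K_p(x,f)^p$ is comparable to $|x'|^{(\alpha-1)(p-n)-1}$. Thus $f\in\D_{p,q}$ for large $\alpha$ if $p>n$, and for small $\alpha$ if $q<n-1$.

\bigskip
\centerline{\bf 3.~Estimates for liftings of curves}

In this section $f\in\D_{\nu,\nu}(\Omega)$. We fix distinct points $a_1,\dots,a_l$ and disjoint balls $B_j=B(a_j,R)$. The letter $M$ denotes constants that may depend on $\G$, $K_O$, $K_I$ and these balls, but on nothing else. Define the measure
$$
\mu(E)=\frac1{|B(0,1)|}\int\limits_{B(0,1)}N(y,f,E)\,dy .
$$
By (1), it is locally finite and absolutely continuous. For $0\le\varphi\le1$, Theorem~1 and Lemma~2 give
\begin{equation}
\mu(\{\varphi=1\})^{1/\nu}-M\|\nabla_H\varphi\|_\nu\le\langle v_\varphi\rangle_{B'}\le\mu(\{\varphi>0\})^{1/\nu}+M\|\nabla_H\varphi\|_\nu . \tag{9}
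\end{equation}
Here $B'$ is one of the balls $B_j$, or the ball $Q_j$ assigned to $B_j$ in Lemma~8 below.

A ball $D$ is called admissible if $8D\Subset\Omega$. For such a ball we put
$$
\theta_j(D)=\frac{|8D\cap f^{-1}(B_j)|}{|8D|},\qquad\text{so that}\quad\sum_j\theta_j(D)\le1.
$$
If $\varphi=\varphi_D$ or $\varphi=\varphi_{4D}$, then $\|\nabla_H\varphi\|_\nu\le C$. Hence (9) and Theorem~1 yield
\begin{equation}
\langle v_\varphi\rangle_{B'}^\nu\le C(\mu(8D)+M),\qquad\int\limits_{B_j}g_\varphi^\nu\,dy\le CK_I\theta_j(D). \tag{10}
\end{equation}

{\bf Lemma~6.} There is $c_0=c_0(\G)>0$ with the following property. Put $\theta_*=c_0/\Lambda$. To every admissible ball $D$ of radius $\rho$ there corresponds an integer $T=T(D)\ge1$ with
\begin{equation}
K_IT^{\nu-1}\le C\Lambda(\mu(8D)+M) \tag{11}
\end{equation}
such that, whenever $\theta_j(D)\le\theta_*$, no continuum $F\subset\overline{3D}$ with $\diam F\ge\rho$ is mapped into $2^{-T}B_j$.

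{\sc Proof.} Suppose that $\theta_j(D)\le\theta_*$ and that such a continuum exists for some integer $T\ge1$. We estimate $T$. Put $u=\psi_{B_j,T}\circ f$.

Assume $c_0\le16^{-\nu}/4$, and let $k\ge1$ be the largest integer with $4\cdot16^\nu\theta_*k^{\nu-1}\le1$. Since $F$ is connected, it contains $k$ points at mutual distances at least $\rho/k$. Let $D_1,\dots,D_k$ be the balls of radius $\rho/(4k)$ about them. The balls $2D_i$ are disjoint and lie in $4D$. The set $f^{-1}(B_j)$ fills more than half of $2D_i$ for at most $2\theta_*(16k)^\nu\le k/2$ indices. For the other indices $u_{2D_i}\le1/2$, while $u=1$ on a continuum in $\overline{D_i}$ joining the centre to the boundary. By Lemma~1,
$$
\int\limits_{4D}|\nabla_Hu|^\nu\,dx\ge ck\ge c_1(\Lambda/c_0)^{\frac1{\nu-1}}.
$$
On the other hand, (8) with $\varphi=\varphi_{4D}$ and (10) give
$$
\int\limits_{4D}|\nabla_Hu|^\nu\,dx\le C_1K_OT^{1-\nu}(\mu(8D)+M)+C_1K_OK_I\theta_* .
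$$
The constants $c_1,C_1$ do not depend on $c_0$, and $K_OK_I\theta_*=c_0\Lambda^{1/(\nu-1)}$. Fix $c_0$ so small that $c_1c_0^{-1/(\nu-1)}\ge2C_1$. Then $\Lambda^{1/(\nu-1)}\le K_OT^{1-\nu}(\mu(8D)+M)$, that is,
$$
K_IT^{\nu-1}\le\Lambda(\mu(8D)+M).
$$
We may take $M\ge K_I$. The least positive integer violating the last inequality has the required properties. \hfill$\square$

To count liftings we refine Theorem~1. Let $\varphi\ge0$ be Lipschitz with compact support in $\Omega$. By Proposition~2, the sums of the indices over $f^{-1}(y)\cap\supp\varphi$ are bounded by some integer $L$. List the numbers $\varphi(x)$, $x\in f^{-1}(y)\cap\supp\varphi$, each repeated $i(x,f)$ times, in decreasing order, and complete the list by zeros to length $L$. Denote the result by $\Phi(y)=(\Phi_1(y),\dots,\Phi_L(y))$. The next lemma is a scalar relative of the Sobolev estimates for the multi-valued inverse in [19].

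{\bf Lemma~7.} The functions $\Phi_k$ are continuous, belong to $W^1_\nu(\G)$, and satisfy $\sum_k|\nabla_H\Phi_k|^\nu\le g_\varphi^\nu$ a.~e.

{\sc Proof.} The power sums of the $\Phi_k$ are continuous by Proposition~2. Hence the ordered numbers $\Phi_k$ are continuous too, and they have compact support. By Lemma~3, all preimages of almost every $y$ have index one. So for Lipschitz $\chi$ with $\chi(0)=0$,
\begin{equation}
\sum_k\chi(\Phi_k)=f_*(\chi\circ\varphi)\quad\text{a.~e.} \tag{12}
\end{equation}
Next,
$$
\Phi_1+\dots+\Phi_k=\inf_{\tau\in\mathbb Q,\ \tau\ge0}\Bigl(k\tau+\sum_i(\Phi_i-\tau)_+\Bigr).
$$
By (12) and Lemma~4, the functions under the infimum have horizontal gradients bounded by $f_*|\xi_\varphi|\le Lg_\varphi\in L_\nu$. The same holds for the infimum. Thus $\Phi_k\in W^1_\nu(\G)$.

Differentiate (12) for $\chi(t)=t^{i+1}$, $i=0,1,\dots$. For almost every $y$ and all $i$,
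$$
\sum_k\Phi_k(y)^i\,\nabla_H\Phi_k(y)=\sum_{x\in f^{-1}(y)}\varphi(x)^i\xi_\varphi(x).
$$
By polynomial interpolation, for each $\tau>0$
$$
\sum_{k:\ \Phi_k(y)=\tau}\nabla_H\Phi_k(y)=\sum_{x\in f^{-1}(y):\ \varphi(x)=\tau}\xi_\varphi(x).
$$
The two sums have the same number of terms. The gradients of two Sobolev functions agree a.~e.\ on the set where the functions agree. Hence, for almost every $y$, each term on the left is the mean of the terms on the right, and $\nabla_H\Phi_k(y)=0$ whenever $\Phi_k(y)=0$. Jensen's inequality completes the proof. \hfill$\square$

The following curves take the place of the radial curves in [13,\,18]. The use of right invariance is borrowed from N.~Varopoulos' proof of the Poincar\'e inequality [23]. Expectation is denoted by $\mathbb E$.

{\bf Lemma~8.} For every ball $B$ there are a ball $Q\subset B$ and a random locally Lipschitz curve $\gamma:[0,\infty)\to B$ such that $\gamma(0)$ is uniformly distributed in $Q$ and, for all integers $T\ge1$ and Borel functions $g\ge0$,
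\begin{equation}
\gamma([T,\infty))\subset2^{-T}B,\qquad
\mathbb E\Bigl(\int\limits_{\gamma|[0,T]}g\,ds\Bigr)^\nu\le CT^{\nu-1}\int\limits_Bg^\nu\,dy. \tag{13}
\end{equation}

{\sc Proof.} We may take $B=B(0,1)$. Put
$$
\rho_k=2^{-k/10},\qquad W_k=B\bigl(\exp(\rho_kX_1/2),\rho_k/20\bigr),\qquad Q=W_0.
$$
The centres of $W_k$ and $W_{k+1}$ are less than $\rho_k/20$ apart. The ball $4W_k$ lies in the ring $0.3\rho_k<d(0,y)<0.7\rho_k$, so these balls have bounded overlap.

Choose constant speed geodesics $\beta_h:[0,1]\to\G$ from $0$ to $h$, depending on $h$ in a Borel way. Let $y_k$ be independent random points, uniformly distributed in $W_k$, and put $h_k=y_k^{-1}y_{k+1}$. On the interval $[k/10,(k+1)/10]$ let $\gamma$ traverse $y_k\beta_{h_k}$. Since $d(0,h_k)<3\rho_k/20$, this arc lies in $4W_k$. This proves the inclusion in (13).

The pair $(y_k,h_k)$ has density at most $C\rho_k^{-2\nu}$. By right invariance of the measure, for each $t\in[0,1]$
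$$
\mathbb E\,g(y_k\beta_{h_k}(t))^\nu\le C\rho_k^{-2\nu}\int\limits_{B(0,3\rho_k/20)}\int\limits_{W_k}g(y\beta_h(t))^\nu\,dy\,dh\le C\rho_k^{-\nu}\int\limits_{4W_k}g^\nu\,dy.
$$
So the integral $I_k$ of $g$ over the $k$th arc satisfies $\mathbb EI_k^\nu\le C\int_{4W_k}g^\nu$. Finally, $(\sum_{k<10T}I_k)^\nu\le(10T)^{\nu-1}\sum_kI_k^\nu$. \hfill$\square$

The next lemma is a substitute for V\"ais\"al\"a's modulus inequality (see [18]).

{\bf Lemma~9.} Fix $\varphi$ as in Lemma~7 and an integer $T\ge1$. Almost surely the curve $\gamma$ of Lemma~8 has the following property. If $\alpha_1,\dots,\alpha_k$ are members of a system of liftings of $\gamma$, and each $\varphi\circ\alpha_i$ equals $1$ at time $0$ and vanishes at some time in $[0,T]$, then
$$
k\le\Bigl(\int\limits_{\gamma|[0,T]}g_\varphi\,ds\Bigr)^\nu .
$$

{\sc Proof.} Let $|\cdot|_\nu$ denote the $\ell^\nu$-norm. Approximate $\Phi$ by smooth mappings, uniformly and in $W^1_\nu$. By (13), along a subsequence the integrals over $\gamma|[0,T]$ of the errors in the gradients tend to zero almost surely. Also by (13), a given null set almost surely contributes nothing to such integrals. Hence Lemma~7 implies that, almost surely,
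\begin{equation}
|\Phi(\gamma(t'))-\Phi(\gamma(t))|_\nu\le\int\limits_{\gamma|[t,t']}g_\varphi\,ds\quad\text{for all }0\le t<t'\le T. \tag{14}
\end{equation}

Let $h_i$ equal $\varphi\circ\alpha_i$ up to its first zero, and let it vanish afterwards. The mapping $h=(h_1,\dots,h_k)$ is continuous on $[0,T]$. Fix $t$, and let $t'$ be close to $t$. If $h_i(t')=0$, then $h_i(t)=0$ by continuity. For the remaining indices, the defining property of a system gives $h_i(t')=\Phi_{\pi(i)}(\gamma(t'))$ with $\pi$ injective. The numbers $h_i(t)$ and $\Phi_{\pi(i)}(\gamma(t))$ are both close to $h_i(t')$, and both lie in the finite set $\{0,\Phi_1(\gamma(t)),\dots,\Phi_L(\gamma(t))\}$. So they are equal. Thus
$$
|h(t')-h(t)|_\nu\le|\Phi(\gamma(t'))-\Phi(\gamma(t))|_\nu
$$
for all $t'$ in a neighborhood of $t$. By compactness, $[0,T]$ has a finite partition whose consecutive points satisfy this inequality. Adding up and using (14), we get $k^{1/\nu}=|h(T)-h(0)|_\nu\le\int_{\gamma|[0,T]}g_\varphi\,ds$. \hfill$\square$

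{\bf Theorem~3.} Let $\Omega=\G$ and $0<5\rho<t$. Put $A_*=\bigl(A(t-5\rho)^{1/\nu}-Mt/\rho\bigr)_+^\nu$. Then, for a suitable constant $M$,
\begin{equation}
\sum_{j=1}^l\bigl(A_*-n(t,a_j)\bigr)_+\le C\Lambda A(t+5\rho)+M(t/\rho)^\nu . \tag{15}
\end{equation}

{\sc Proof.} Put $U=B(0,t-3\rho)$. Let $\mathcal B$ be the family of balls of radius $\rho$ centred at the points of a maximal $\rho$-separated subset of $U$. It covers $U$ and has at most $C(t/\rho)^\nu$ members. For $D\in\mathcal B$ we have $\overline{3D}\subset B(0,t)$. The balls $8D$ lie in $B(0,t+5\rho)$ and have bounded overlap.

Fix $j$, and let $\gamma$ and $Q_j$ be given by Lemma~8 for the ball $B_j$. Apply (9) to a cut-off function which equals $1$ on $B(0,t-5\rho)$, vanishes outside $U$, and has Lipschitz constant at most $1/\rho$. We obtain
\begin{equation}
\mathbb E\,N(\gamma(0),f,U)\ge A_* . \tag{16}
\end{equation}

Almost surely all preimages of $\gamma(0)$ have index one. Take a system of maximal liftings of $\gamma$ starting at the points of $f^{-1}(\gamma(0))\cap U$. Assign each lifting to a ball $D\in\mathcal B$ containing its initial point, and call it long if it leaves $\overline{3D}$. Since $\gamma$ tends to $a_j$, Proposition~2 shows that at most $n(t,a_j)$ liftings are not long. We bound the number of long liftings assigned to $D$ by a random variable $Y_D$.

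{\sl The case} $\theta_j(D)>\theta_*$. Take $Y_D=N(\gamma(0),f,D)$. By (10), $\mathbb EY_D\le C(\mu(8D)+M)$. Note that here $1\le\Lambda\theta_j(D)/c_0$.

{\sl The case} $\theta_j(D)\le\theta_*$. Put $T=T(D)$. A long lifting must leave $2D$ by time $T$. Otherwise its arc from time $T$ to its first exit from $3D$ would be a continuum excluded by Lemma~6. By Lemma~9 with $\varphi=\varphi_D$, we can take $Y_D=(\int_{\gamma|[0,T]}g_\varphi\,ds)^\nu$. By (13) and (10), $\mathbb EY_D\le CK_IT^{\nu-1}\theta_j(D)$.

In view of (11), in both cases
$$
\mathbb EY_D\le C\Lambda\theta_j(D)(\mu(8D)+M).
$$
Almost surely $N(\gamma(0),f,U)\le n(t,a_j)+\sum_DY_D$. No term of this inequality depends on the choice of liftings, so we may take expectations. By (16),
$$
(A_*-n(t,a_j))_+\le C\Lambda\sum_{D\in\mathcal B}\theta_j(D)(\mu(8D)+M).
$$
Summing over $j$ and using $\sum_j\theta_j(D)\le1$, we arrive at (15). \hfill$\square$

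\bigskip
\centerline{\bf 4.~Picard type theorems and removable singularities}

Theorems~4 and~5 together make up Theorem~A.

{\bf Theorem~4.} If $f\in\D_{p,q}(\G)$, $\nu-1<q\le p\le\nu$ and $q<\nu$, then $p<\nu$ and $f(\G)=\G$.

{\sc Proof.} If $p=\nu$, then Corollary~1 and (2) give $K_\nu(x,f)\ge1$ a.~e. This is impossible for a function in $L_\kappa(\G)$ with $\kappa<\infty$. Hence $p<\nu$, and $r\ge s>\nu$.

Suppose that $f$ omits $a$, and take $\varphi=\varphi_{B(0,t)}$, $t\ge1$. The function $v_\varphi$ vanishes near $a$. By Theorem~1,
$$
\|\nabla_Hv_\varphi\|_s\le CK_{p,q}(f)^{\nu-1}t^{\nu/r-1}\to0\quad\text{as }t\to\infty.
$$
By the Morrey inequality, $v_\varphi\to0$ in $L_\infty$ on bounded sets. But $v_\varphi\ge1$ on the nonempty open set $f(B(0,1))$, a contradiction. \hfill$\square$

{\bf Theorem~5.} Let $f\in\D_{\nu,\nu}(\G)$. There is a set $E\subset[1,\infty)$ with $\int_Edt/t<\infty$ such that
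\begin{equation}
\limsup_{t\to\infty,\ t\notin E}\ \sum_{j=1}^l\Bigl(1-\frac{n(t,a_j)}{A(t)}\Bigr)_+\le C\Lambda \tag{17}
\end{equation}
for all distinct $a_1,\dots,a_l\in\G$. In particular, $f$ omits at most $C\Lambda$ points.

{\sc Proof.} An omitted point contributes $1$ to the sum, so it suffices to prove (17). The function $A(t)=\mu(B(0,t))$ is continuous and nondecreasing.

{\sl The case of unbounded $A$.} Choose $t_k$ with $A(t_k)=k^{3\nu}$, $k\ge3$. For $t\in[t_k,t_{k+1})$ put $\rho=t/k^2$. Let $E$ consist of those $t\ge\max\{1,t_3\}$ for which $[t-5\rho,t+5\rho]\not\subset[t_k,t_{k+1}]$. The part of $E$ in $[t_k,t_{k+1})$ has logarithmic measure $O(k^{-2})$, so $\int_Edt/t<\infty$. As $t\to\infty$ outside $E$,
$$
A(t\pm5\rho)=(1+o(1))A(t),\qquad t/\rho=k^2=o(A(t)^{1/\nu}).
$$
Hence $A_*=(1+o(1))A(t)$. Dividing (15) by $A(t)$ gives (17).

{\sl The case of bounded $A$.} Choose compactly supported Lipschitz functions $0\le\varphi_k\uparrow1$ with $\|\nabla_H\varphi_k\|_\nu\to0$; suitable functions $\psi_{B,T}$ will do. Then $v_{\varphi_k}^\nu\uparrow N(\cdot,f,\G)$, and $\|\nabla_Hv_{\varphi_k}\|_\nu\to0$ by Theorem~1. The Poincar\'e inequality shows that $N(y,f,\G)=L$ a.~e., where $L=\lim_{t\to\infty}A(t)$. This number is positive because $f$ is open. We claim that, for every $a$, $n(t,a)\ge L$ when $t$ is large. The sum in (17) then vanishes for large $t$.

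Suppose that the claim fails for $a$. Take $y\in B(a,1)$ with $L$ preimages. By Proposition~2, a geodesic from $y$ to $a$ has an unbounded maximal lifting. Take also a curve which starts at a point of $f(\G)$, stays outside $B(a,2)$, and tends to infinity. Its maximal liftings are unbounded as well. Thus the function $u=\varphi_{B(a,1)}\circ f$ equals $1$ on one unbounded curve and $0$ on another. Fix $\tau\in(\nu-1,\nu)$. Lemma~1, applied to both curves, gives
$$
t^{\tau-\nu}\int\limits_{B(0,2t)}|\nabla_Hu|^\tau\,dx\ge c\quad\text{for large }t.
$$
However, $\int_\G|\nabla_Hu|^\nu\le CK_OL<\infty$ by (1). By H\"older's inequality, the upper limit of the left side is at most $C\|\nabla_Hu\mid L_\nu(\G\setminus B)\|^\tau$ for every fixed ball $B$. It is therefore zero, a contradiction. \hfill$\square$

{\bf Remark~2.} D.~Drasin and P.~Pankka [6] showed that every finite subset of $\mathbb R^n$, $n\ge3$, is omitted by some nonconstant entire quasiregular mapping. So finiteness is the best conclusion that holds for all Carnot groups, and the bound must grow with the distortion. We do not know whether the power of the distortion in $\Lambda$ is optimal.

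We turn to isolated singularities. The following statement is equivalent to Theorem~B.

{\bf Theorem~6.} Let $\Omega=B(b,R_0)\setminus\{b\}$, and let $f\in\D_{\nu,\nu}(\Omega)$ have no limit at $b$ in $\G\cup\{\infty\}$. Then $f$ omits at most $C\Lambda$ points.

{\sc Proof.} Let $a_1,\dots,a_l$ be omitted. We keep the notation of Section~3. By Proposition~2, no maximal lifting of a geodesic ending at $a_j$ stays in a compact subset of $\Omega$.

Let $D$ be admissible, $T=T(D)$, and $\theta_j(D)\le\theta_*$. Then $f(2D)$ misses $2^{-T}B_j$. Indeed, otherwise a geodesic in $2^{-T}B_j$ ending at $a_j$ would have a lifting which starts in $2D$ and leaves $3D$, contrary to Lemma~6. So for $\varphi=\varphi_D$ the function $v_\varphi$ vanishes on $2^{-T}B_j$. By (3) and (10), $\langle v_\varphi\rangle_{B_j}^\nu\le CK_IT^{\nu-1}\theta_j(D)$. Now (9) and (11) give
$$
\mu(D)\le C\Lambda\theta_j(D)\mu(8D)+M.
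$$
This inequality is trivial when $\theta_j(D)>\theta_*$. Summing over $j$, we get
\begin{equation}
l\,\mu(D)\le C\Lambda\mu(8D)+M . \tag{18}
\end{equation}

The next step is a variant of Rickman's hunting lemma (see [4]). Let $D_0=B(z_0,\rho_0)$ satisfy $16D_0\Subset\Omega$. Let $S$ be the supremum of $\mu(D)$ over the balls $D=B(z,\rho)$ with $d(z,z_0)+16\rho\le16\rho_0$. It is finite. For such $D$, the ball $8D$ is covered by at most $C$ balls of radius $\rho/2$ centred in $8D$, and these belong to the same family. Hence (18) gives $lS\le C_2\Lambda S+M$ with $C_2=C_2(\G)$.

If $l\le2C_2\Lambda$, we are done. Otherwise $\mu(D_0)\le S\le M$. By (11), there is then an integer $T_0$ such that $T(D)\le T_0$ whenever $128D\Subset\Omega$. Enlarging $T_0$, we may assume that the balls $2^{-T_0}B_j$ miss the compact set $f(\Sigma)$, where $\Sigma=\{x:d(b,x)=R_0/2\}$.

By Theorem~2, we can apply [22, Corollary~7]: if a mapping with bounded distortion has no limit at an isolated boundary point, then the set it omits in any punctured neighborhood of that point has zero capacity in $W^1_\nu(\G)$. In particular, $f(B(b,R_0/2)\setminus\{b\})$ is dense. Choose $x_j$ in this punctured ball with $f(x_j)\in2^{-T_0}B_j$. Let $\alpha_j$ be a maximal lifting, starting at $x_j$, of a geodesic from $f(x_j)$ to $a_j$. It does not meet $\Sigma$ and does not stay in a compact subset of $\Omega$. Therefore it comes arbitrarily close to $b$.

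Fix $0<t<\min_jd(b,x_j)$. Cover the sphere $\{x:d(b,x)=t\}$ by at most $C$ balls $D$ of radius $t/256$ centred on it. They satisfy $128D\Subset\Omega$. Each $\alpha_j$ meets one of these balls $D$ and leaves $3D$, and its image lies in $2^{-T(D)}B_j$. By Lemma~6, $\theta_j(D)>\theta_*$. For a given $D$ this happens for at most $1/\theta_*$ indices $j$. Hence $l\le C/\theta_*=C\Lambda/c_0$. \hfill$\square$

{\bf Corollary~2.} Under the assumptions of Theorem~6, all values in $\G$, with at most $C\Lambda$ exceptions, are taken infinitely often in every punctured neighborhood of $b$.

{\sc Proof.} Any finite collection of exceptional values is omitted in some smaller punctured ball, to which Theorem~6 applies. \hfill$\square$

\vskip 0.5cm
\centerline{REFERENCES}

\begin{enumerate}

\item Ball J.~M. {\it Global invertibility of Sobolev functions and the interpenetration of matter}// Proc. Roy. Soc. Edinburgh Sect. A. -- 1981. -- V.~88. -- P.~315--328.

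\item Basalaev S.~G., Vodopyanov S.~K. {\it Openness and discreteness of mappings of finite distortion on Carnot groups}// Sibirsk. Mat. Zh. -- 2023. -- V.~64. -- N.~6. -- P.~1151--1159.

\item Baykin A.~N., Vodop'yanov S.~K. {\it Capacity estimates, Liouville's theorem, and singularity removal for mappings with bounded $(p,q)$-distortion}// Sibirsk. Mat. Zh. -- 2015. -- V.~56. -- N.~2. -- P.~290--321.

\item Bonk M., Poggi-Corradini P. {\it The Rickman--Picard theorem}// arXiv:1807.07683.

\item Dairbekov N.~S. {\it Mappings with bounded distortion of two-step Carnot groups}// Proceedings on Analysis and Geometry. -- Novosibirsk: Sobolev Institute Press. -- 2000. -- P.~122--155.

\item Drasin D., Pankka P. {\it Sharpness of Rickman's Picard theorem in all dimensions}// Acta Math. -- 2015. -- V.~214. -- P.~209--306.

\item Haj{\l}asz P., Koskela P. {\it Sobolev met Poincar\'e}// Mem. Amer. Math. Soc. -- 2000. -- V.~145. -- N.~688.

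\item Heinonen J., Holopainen I. {\it Quasiregular maps on Carnot groups}// J. Geom. Anal. -- 1997. -- V.~7. -- P.~109--148.

\item Heinonen J., Koskela P. {\it Quasiconformal maps in metric spaces with controlled geometry}// Acta Math. -- 1998. -- V.~181. -- P.~1--61.

\item Isangulova D.~V. {\it Topological properties of mappings with finite distortion on Carnot groups}// Sibirsk. Mat. Zh. -- 2024. -- V.~65. -- N.~1. -- P.~57--73.

\item Kangasniemi I., Zhu Y. {\it The Great Picard theorem for quasiregular values}// arXiv:2610.27976.

\item Kleiner B., M\"uller S., Xie X. {\it Pansu pullback and exterior differentiation for Sobolev maps on Carnot groups}// arXiv:2007.06694.

\item Markina I., Vodopyanov S. {\it On value distributions for quasimeromorphic mappings on $\mathbb H$-type Carnot groups}// Bull. Sci. Math. -- 2006. -- V.~130. -- P.~467--523.

\item Martio O. {\it A capacity inequality for quasiregular mappings}// Ann. Acad. Sci. Fenn. Ser. A I. -- 1970. -- N.~474. -- P.~1--18.

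\item Onninen J., Zhong X. {\it Mappings of finite distortion: a new proof for discreteness and openness}// Proc. Roy. Soc. Edinburgh Sect. A. -- 2008. -- V.~138. -- P.~1097--1102.

\item Reshetnyak Yu.~G. {\it Space mappings with bounded distortion} -- Providence: Amer. Math. Soc. -- 1989.

\item Rickman S. {\it On the number of omitted values of entire quasiregular mappings}// J. Analyse Math. -- 1980. -- V.~37. -- P.~100--117.

\item Rickman S. {\it Quasiregular mappings} -- Berlin: Springer-Verlag. -- 1993.

\item Soultanis E. {\it Pull-back of differential forms by multi-valued Sobolev maps, and the quasiregularity of the multi-valued inverse of a quasiregular map}// arXiv:2511.19357.

\item \v{S}ver\'ak V. {\it Regularity properties of deformations with finite energy}// Arch. Rational Mech. Anal. -- 1988. -- V.~100. -- P.~105--127.

\item Titus C.~J., Young G.~S. {\it The extension of interiority, with some applications}// Trans. Amer. Math. Soc. -- 1962. -- V.~103. -- P.~329--340.

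\item Ukhlov A., Vodopyanov S.~K. {\it Mappings with bounded $(P,Q)$-distortion on Carnot groups}// Bull. Sci. Math. -- 2010. -- V.~134. -- P.~605--634. (Statement numbers refer to the arXiv version.)

\item Varopoulos N.~Th. {\it Fonctions harmoniques sur les groupes de Lie}// C. R. Acad. Sci. Paris S\'er. I. -- 1987. -- V.~304. -- P.~519--521.

\item Villamor E., Manfredi J. {\it An extension of Reshetnyak's theorem}// Indiana Univ. Math. J. -- 1998. -- V.~47. -- P.~1131--1145.

\item Vodop'yanov S.~K. {\it $\mathcal P$-differentiability on Carnot groups in different topologies and related topics}// Proceedings on Analysis and Geometry. -- Novosibirsk: Sobolev Institute Press. -- 2000. -- P.~603--670.

\item Vodopyanov S.~K. {\it Foundations of the theory of mappings with bounded distortion on Carnot groups}// Contemp. Math. -- 2007. -- V.~424. -- P.~303--344.

\item Vodop'yanov S.~K., Ukhlov A.~D. {\it Approximately differentiable transformations and change of variables on nilpotent groups}// Siberian Math. J. -- 1996. -- V.~37. -- N.~1.

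\end{enumerate}

\end{document}
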